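\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\B{{\mathbb B}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\LL{{\mathcal L}}
\def\EE{{\mathcal E}}
\def\KK{{\mathcal K}}
\def\GG{{\mathcal G}}
\def\VV{{\mathcal V}}
\def\CC{{\mathcal C}}
\def\ind{{\mathbf 1}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

\begin{document}
\title{Local limit and pointwise fluctuations\\ for internal DLA}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the boundary of the internal DLA cluster on $\Z^d$ at the scale of the lattice, for every $d\ge2$. Seen from a distant site $x$, the delays with which sites join the cluster converge, at a polynomial rate, to a limit which depends only on the direction of $x$.

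In dimension three or more, the limit is a stationary and mixing field whose covariance is asymptotic to the Newtonian kernel. In dimension two, the increments converge, and the delay at $x$ is asymptotically an independent Gaussian variable of variance $(\log\|x\|)/2\pi$. This solves the problem of fluctuations in a given direction. We also find the asymptotics of the two-point function, and show that the centered delays scale to the augmented Gaussian free field in all dimensions.
\end{abstract}

\section{Introduction}
We identify the law of internal diffusion limited aggregation (internal DLA) near a distant site. The model, due to Meakin and Deutch \cite{MD} and to Diaconis and Fulton \cite{DF}, is the following. Let $d\ge2$, and let $S_1,S_2,\dots$ be independent simple random walks started at the origin of $\Z^d$. Put $A(0)=\emptyset$ and
\[
A(k)=A(k-1)\cup\{X_k\},
\]
where $X_k$ is the first site outside $A(k-1)$ visited by $S_k$. As in \cite{AG3}, a walk stopped by this rule is an \emph{explorer}, and it \emph{settles} at $X_k$. For real $t$, $A(t)$ means $A(\lfloor t\rfloor)$. We write $\|\cdot\|$ for the Euclidean norm, $\omega_d$ for the volume of the unit ball, and
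\[
\B(x,r)=\{y\in\Z^d:\|y-x\|<r\},\quad \B_r=\B(0,r),\quad
V(r)=\omega_dr^d,\quad \sigma(r)=d\omega_dr^{d-1}.
\]

Lawler, Bramson and Griffeath \cite{LBG} proved that the cluster is asymptotically a ball, and Lawler \cite{La} that the error is subdiffusive. Asselah and Gaudilli\`ere \cite{AG1,AG2}, and Jerison, Levine and Sheffield \cite{JLS1,JLS2}, brought the error down to a logarithm. We use the following form of this result, which combines Theorem 1 of \cite{JLS1} and Theorem 1 of \cite{JLS2}.

\begin{theorem}[\cite{JLS1,JLS2}]\label{th-known}
Let $f(r)=\log r$ if $d=2$, and $f(r)=\sqrt{\log r}$ if $d\ge3$. For each $\gamma$ there is $a$ such that, for $r$ large,
\[
P\big(\B_{r-af(r)}\subset A(V(r))\subset\B_{r+af(r)}\big)\ge1-r^{-\gamma}.
\]
\end{theorem}

Asselah and Gaudilli\`ere \cite{AG3} then showed that the order $\sqrt{\log r}$ is attained when $d\ge3$. These results concern the worst site of the boundary. At the other extreme, macroscopic averages are governed by a variant of the Gaussian free field \cite{JLS3}; see \cite{Da} for extended sources in the plane, and \cite{BSY} for cylinders.

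Neither kind of result tells what the cluster looks like near one prescribed site. The problem of fluctuations in a given direction was raised by Jerison, Levine and Sheffield. It is taken up in \cite{AG3}, where a one-sided tail bound is obtained: a site at depth $u$ in the ball of radius $n$ is still vacant with probability at most $e^{-\kappa u^2}$ if $d\ge3$, and $e^{-\kappa u^2/\log n}$ if $d=2$. To our knowledge, no limit law was known in any dimension.

For $x\neq0$, define the arrival time and the \emph{delay} by
\begin{equation}\label{def-L}
T(x)=\min\{k:x\in A(k)\},\qquad L(x)=\frac{T(x)-V(\|x\|)}{\sigma(\|x\|)}.
\end{equation}
Thus $L(x)$ is measured in layers of unit thickness. It is the linearized form of the lateness function of \cite{JLS3}. Let $\Gamma$ be the Newtonian kernel,
\[
\Gamma(y)=\frac{\|y\|^{2-d}}{d(d-2)\omega_d}\quad(d\ge3),\qquad
\Gamma(y)=-\frac{1}{2\pi}\log\|y\|\quad(d=2).
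\]
Our main result is that the field of delays has a local limit.

\begin{theorem}\label{th-3}
Let $d\ge3$. There are constants $c,C>0$, and a random field $\LL_\theta$ on $\Z^d$ for each unit vector $\theta$, with the following properties.
\begin{itemize}
\item[(i)] If $\|x\|\ge C$ and $\theta=x/\|x\|$, then $L$ and $\LL_\theta$ can be coupled so that
\begin{equation}\label{main}
E\Big[\max_{\|y\|<\|x\|^c}\big|L(x+y)-\LL_\theta(y)\big|^2\Big]\le C\|x\|^{-c}.
\end{equation}
\item[(ii)] The law of $\LL_\theta$ is weakly continuous in $\theta$. It is invariant and mixing under the translations of $\Z^d$.
\item[(iii)] $\LL_\theta(0)$ is centered, has no atom, and $P(|\LL_\theta(0)|>u)\le Ce^{-cu^2}$.
\item[(iv)] Uniformly in $\theta$, $E[\LL_\theta(0)\LL_\theta(y)]=\Gamma(y)\big(1+O(\|y\|^{-1/3})\big)$ for $y\ne0$.
\end{itemize}
\end{theorem}

In the plane, the interface is delocalized, and the limit splits into two independent parts.

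\begin{theorem}\label{th-2}
Let $d=2$. There are constants $c,C>0$, and random fields $\LL_\theta$ on $\Z^2$ with $\LL_\theta(0)=0$, with the following properties.
\begin{itemize}
\item[(i)] The estimate \eqref{main} holds with $L(x+y)-L(x)$ in place of $L(x+y)$. The field $\LL_\theta$ has stationary increments, and its law is weakly continuous in $\theta$.
\item[(ii)] If $\|x\|\to\infty$ and $x/\|x\|\to\theta$, then, with $Z$ standard Gaussian and independent of $\LL_\theta$,
\[
\bigg(\frac{L(x)}{\sqrt{(\log\|x\|)/2\pi}}\,,\ \big(L(x+y)-L(x)\big)_{y\in\Z^2}\bigg)
\ \xrightarrow{\ \rm law\ }\ (Z,\LL_\theta).
\]
\item[(iii)] There is a continuous function $v$ on the circle such that
\[
E[L(x)]=O(\|x\|^{-c}),\qquad
\var L(x)=\frac{\log\|x\|}{2\pi}+v\Big(\frac{x}{\|x\|}\Big)+O(\|x\|^{-c}).
\]
\item[(iv)] Uniformly in $\theta$, $E[\LL_\theta(y)^2]=\frac1\pi\log\|y\|+O(1)$ for $y\neq0$.
\end{itemize}
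\end{theorem}

\begin{remark}
In terms of the cluster, the theorems read as follows. Let $d\ge3$, and let $\|x\|\to\infty$, $x/\|x\|\to\theta$ and $r-\|x\|\to s$. Then $A(V(r))-x$ converges in law, for the product topology, to
\[
\{y\in\Z^d:\ y\cdot\theta+\LL_\theta(y)\le s\}.
\]
As $s$ increases, this is a stationary interface moving at unit speed in the direction $\theta$. When $d=2$, $P(x\in A(\pi r^2))$ differs by $o(1)$ from $P\big(Z\sqrt{(\log\|x\|)/2\pi}\le r-\|x\|\big)$, uniformly in $r$.
\end{remark}

Our last result links the lattice scale to the macroscopic one. Let $p_x$ be the Poisson kernel, with pole $x$, of the ball of radius $\|x\|$, and set
\begin{gather*}
p_x(y)=\frac{\|x\|^2-\|y\|^2}{d\omega_d\|x\|\,\|x-y\|^d},\qquad
K_x(y)=\big(p_x(y)-p_x(0)\big)\ind_{\|y\|<\|x\|},\\
\KK(x,x')=\int_{\R^d}K_x(y)K_{x'}(y)\,dy .
\end{gather*}
The kernel $\KK$ is the covariance of the augmented Gaussian free field of \cite{JLS3}, with its averages on centered spheres removed. These averages are absent because our number of explorers is not Poissonized.

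\begin{theorem}\label{th-cov}
Let $d\ge2$. For distinct sites with $2\le\|x\|\le\|x'\|\le2\|x\|$,
\begin{equation}\label{two-point}
\cov\big(L(x),L(x')\big)=\KK(x,x')+O\big((\log\|x\|)^C\,\|x-x'\|^{3/2-d}\big).
\end{equation}
Moreover, if $\phi$ is continuous with compact support in $\R^d\setminus\{0\}$, then
\begin{equation}\label{gff}
n^{-1-d/2}\sum_{x\in\Z^d}\phi(x/n)\big(L(x)-E[L(x)]\big)
\end{equation}
converges in law to a centered Gaussian variable of variance $\iint\phi(x)\phi(x')\KK(x,x')\,dx\,dx'$.
\end{theorem}

\begin{remark}
In \cite{JLS3}, the lateness function is shown to converge when $d=2$. For $d\ge3$, the limit theorem there concerns sums of discrete harmonic polynomials over the cluster, and the lateness function is left open because of arithmetic irregularities of lattice balls. Theorem~\ref{th-cov} answers this question after centering by the mean. We do not claim that the centering can be dropped. Correlation functions of the planar \emph{scaling limit} were computed in \cite{Da}, whereas \eqref{two-point} concerns individual sites.
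\end{remark}

The proofs start from the fact that an extra explorer may be launched last. It then affects the cluster near $x$ only if a single random walk reaches that region before leaving a slightly larger ball. We deduce that all the irregularities present when the cluster is at distance $\|x\|^\varepsilon$ from $x$ are felt at $x$ through one number, which shifts the origin of time. That number is the martingale of \cite{JLS1}. The idea of holding particles back and releasing them into a filled region is that of the water level coupling of Levine and Silvestri \cite{LS}. The abelian property is used to bound the influence of one explorer in \cite{BSY}; here we compute this influence to leading order.

Section~\ref{sec-not} gathers notation and estimates on the harmonic measure. Section~\ref{sec-flat} compares the last layers of the cluster with a flat model. Section~\ref{sec-lim} constructs the local limit. Section~\ref{sec-cov} proves Theorem~\ref{th-cov} and completes the proofs of Theorems~\ref{th-3} and~\ref{th-2}.

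\section{Notation and Prerequisites}\label{sec-not}
The constants $c,C$ depend only on $d$ and may change from line to line. Under $\P_y$, $S$ is a simple random walk started at $y$, and $H(\Lambda)=\inf\{t\ge0:S(t)\in\Lambda\}$. The outer boundary of $\Lambda\subset\Z^d$ is $\partial\Lambda$, and
\[
\nu_\Lambda(y,z)=\P_y\big(S(H(\Lambda^c))=z\big),\qquad
\Delta f(y)=\frac1{2d}\sum_{z\sim y}\big(f(z)-f(y)\big).
\]
A function on the lattice is harmonic where $\Delta f=0$. Sets are identified with their indicator functions.

Throughout, $x$ is a site whose norm $n=\|x\|$ is large, $\sigma=\sigma(n)$, and $\lambda=\log^2n$. A quantity is \emph{negligible} if it is $O(n^{-\gamma})$ for every $\gamma$. By Theorem~\ref{th-known} and a union bound, the event
\begin{equation}\label{good}
\EE=\big\{\B_{r-\lambda}\subset A(V(r))\subset\B_{r+\lambda}\ \text{ for all } r\in[\sqrt n,n^2]\big\}
\end{equation}
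has a complement of negligible probability. The same theorem shows that each moment of $T(x)$ is bounded by a power of $n$, and that
\begin{equation}\label{mom}
E\Big[\max_{y\in\B(x,n/2)}|L(y)|^4\Big]\le C\log^4n .
\end{equation}
A spherical shell $\Sigma\subset\Z^d$ of width $b\ge1$ has at most $Cb\rho^{d-1}$ sites in any ball of radius $\rho\ge1$. Hence, for any $z$,
\begin{equation}\label{shell}
\sum_{y\in\Sigma,\ \|y-z\|\ge\rho}\|y-z\|^{-d}\le \frac{Cb}{\rho}.
\end{equation}

\subsection{The abelian property}
We use the construction of \cite{DF}. Each site carries an infinite stack of independent instructions, each pointing to a uniformly chosen neighbor. Start from a finite configuration of particles $\eta$. As long as some site holds two particles or more, move one of them according to the next instruction at that site. The final occupied set $A(\eta)$ does not depend on the order of the moves, and increases with $\eta$. The sequence $(A(k\delta_0))_k$ is internal DLA.

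If the moves are chosen on the basis of the instructions already read, the unread instructions form fresh stacks. So we may hold explorers back, or freeze them, and let them go later as independent walks. For finite sets $\Lambda,W,O$ and a finite configuration $\zeta$, launching the explorers of $\zeta$ one after the other gives
\begin{equation}\label{last}
P\big(A(\Lambda+\zeta)\cap W\ne\Lambda\cap W,\ A(\Lambda+\zeta)\subset O\big)
\le\sum_y\zeta(y)\,\P_y\big(H(W)<H(O^c)\big).
\end{equation}

\subsection{On the harmonic measure}
Let $G$ be the Green function of $S$ if $d\ge3$, and minus the potential kernel if $d=2$, so that $\Delta G=-\delta_0$. By \cite[Theorems 4.3.1 and 4.4.4]{LL},
\begin{equation}\label{green}
G=2d\,\Gamma+\kappa_d+\mathcal R,\qquad |\mathcal R(y)|\le C\|y\|^{-d}\quad(y\ne0),
\end{equation}
where the constant $\kappa_d$ is zero for $d\ge3$. Taylor's formula gives $\Delta\mathcal R=O(\|y\|^{-d-2})$. The usual interior estimate bounds the increments of a function $f$ at $y$ by $C(\rho^{-1}\max|f|+\rho\max|\Delta f|)$, with maxima over $\B(y,\rho)$. Thus the increments of $\mathcal R$ are $O(\|y\|^{-d-1})$.

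With $w=y-x$, we have
\begin{equation}\label{dipole}
p_x(y)=\frac{2x}{n}\cdot\nabla\Gamma(w)-\frac{\|w\|^{2-d}}{d\omega_dn},\qquad p_x(0)=\frac1\sigma .
\end{equation}
Following \cite{JLS1}, we discretize this dipole. Let $\tilde G=(d-2)G/2d$ if $d\ge3$, $\tilde G=1/2\pi$ if $d=2$, and
\[
P_x(y)=\frac1{2dn}\sum_{i=1}^dx_i\big(G(w+e_i)-G(w-e_i)\big)-\frac{\tilde G(w)}n .
\]
This function is bounded, and harmonic where $\|w\|>1$. For $2\le\|w\|\le10n$ and $j=0,1,2$,
\begin{equation}\label{Pp}
|P_x(y)-p_x(y)|\le C\|w\|^{-d-1},\qquad |\nabla^jp_x(y)|\le C\|w\|^{1-d-j}.
\end{equation}
Note also that $p_x(y)\asymp(n-\|y\|)\|y-x\|^{-d}$ for $\|y\|<n$. The first lemma is a variant of estimates in \cite{LBG,JLS2}.

\begin{lemma}\label{lem-hit}
For $\rho\ge1$ and $y\in\B_{n+3\rho}$,
\[
\P_y\big(H(\B(x,\rho))<H(\B_{n+3\rho}^c)\big)\le C\rho^{d-1}\,\frac{n+4\rho-\|y\|}{(\rho+\|y-x\|)^d}.
\]
\end{lemma}
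\begin{proof}
Let $x^+$ be a site nearest to $(n+C_0\rho)x/n$, where $C_0$ is a large constant. On $\B_{n+3\rho+1}$, the function $P_{x^+}$ is harmonic and, by \eqref{Pp}, within a factor $2$ of $p_{x^+}$. It is at least $c\rho^{1-d}$ on $\B(x,\rho)$. Optional stopping gives the result.
\end{proof}

Taking $\rho=1$ gives the first of the following bounds, valid for $y\in\B_r$ and $z\in\partial\B_r$. The second is \cite[Lemma 6.3.7]{LL}.
\begin{equation}\label{hm}
\nu_{\B_r}(y,z)\le C\,\frac{r+1-\|y\|}{\|y-z\|^d},\qquad \nu_{\B_r}(0,z)\asymp r^{1-d}.
\end{equation}
The next lemma says that, seen from the vicinity of $x$, a walk started at $y$ is worth $\sigma p_x(y)$ walks started at the origin.

\begin{lemma}\label{lem-martin}
Let $C\le\rho\le n/2$, $D=\B_{n-\rho}$ and $z\in\partial D$. If $s:=n-\|y\|\ge4\|z-x\|$, then
\[
\nu_D(y,z)=\nu_D(0,z)\,\sigma p_x(y)\Big(1+O\Big(\frac1{\sqrt s}+\frac{\|z-x\|}s\Big)\Big).
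\]
\end{lemma}
\begin{proof}
Put $r=n-\rho$ and $k(y,w)=(r^2-\|y\|^2)\|y-w\|^{-d}$. The hypotheses give $r-\|y\|\ge s/2$ and $k(y,z)/k(0,z)=\sigma p_x(y)(1+O(\|z-x\|/s))$. By \eqref{hm}, $\nu_D(0,z)/k(0,z)\asymp1/r$. So it suffices to prove
\begin{equation}\label{goal}
\frac{\nu_D(y,z)}{k(y,z)}-\frac{\nu_D(0,z)}{k(0,z)}=O\Big(\frac1{r\sqrt s}\Big).
\end{equation}
Let $G_D$ be the Green function of $D$, and $U=\{w\in D\cup\partial D:\|w\|\ge r-2\sqrt s\}$. We first show that
\begin{equation}\label{GD}
G_D(y,w)=\frac{2k(y,w)}{\omega_dr}\big(r-\|w\|+O(1)\big),\qquad w\in U.
\end{equation}
Note that $k(y,w)/r\asymp s\|w-y\|^{-d}$. For $y\neq0$, let $y^*=r^2y/\|y\|^2$ and
\[
g(w)=2d\,\Gamma(w-y)-2d\,\Gamma\Big(\frac{\|y\|}r(w-y^*)\Big).
\]
The squared norm of the second argument is $\|w-y\|^2+(r^2-\|y\|^2)(r^2-\|w\|^2)/r^2$. A first order expansion therefore shows that $g(w)$ has the form of the right-hand side of \eqref{GD}.

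The second term of $g$ is a multiple of $\Gamma(w-y^*)$ plus a constant. In both terms replace $2d\,\Gamma$ by $G-\kappa_d$, interpolating $G$ multilinearly since $y^*$ need not be a site. By \eqref{green}, this changes $g$ by $O(\|w-y\|^{-d})$ on $U$. It produces a function $g'$ such that $G_D(y,\cdot)-g'$ is harmonic in $D$, and is $O(s\|w-y\|^{-d})$ on $\partial D$. Let $y^+$ be a site nearest to $(r+s)y/\|y\|$. Then $P_{y^+}$ is harmonic in $D$, and $P_{y^+}(w)\asymp s\|w-y\|^{-d}$ on $U$. The maximum principle yields \eqref{GD}. The case $y=0$ is the same, with the constant $\Gamma(re_1)$ in the second term of $g$, and $y^+$ near $2re_1$.

By \eqref{GD} for $y$ and for $0$, the function
\[
f=r\Big(\frac{G_D(y,\cdot)}{k(y,z)}-\frac{G_D(0,\cdot)}{k(0,z)}\Big)
\]
is bounded by $C$ on $D\cap\B(z,\sqrt s)$ and on the boundary of this set. It is harmonic in this set and vanishes on $\partial D$. From a neighbor of $z$, the walk leaves $\B(z,\sqrt s)$ before leaving $D$ with probability at most $C/\sqrt s$. To see this, put $u(w)=1+(z-w)\cdot z/\|z\|$ and apply optional stopping to $\|w-z\|^2+d\,u(w)(2\sqrt s-u(w))$. This function is harmonic, and at least $\|w-z\|^2$ in the region considered. Hence $f=O(1/\sqrt s)$ at the neighbors of $z$ in $D$. Since $\nu_D(y,z)=\frac1{2d}\sum_{w\sim z,\,w\in D}G_D(y,w)$, we obtain \eqref{goal}.
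\end{proof}

Finally, we need a mean value property with a vanishing error. Fix a smooth non-increasing function $\psi$, equal to $1$ on $(-\infty,-1]$, with $\psi(u)+\psi(-u)=1$.

\begin{lemma}\label{lem-mean}
Let $1\le h\le m/4$, $m^3\le n$, $r=n-m$ and $\chi(y)=\psi((\|y\|-r)/h)$. Then
\[
\sum_y\chi(y)P_x(y)=V(r)/\sigma+O(1/h).
\]
\end{lemma}
\begin{proof}
By \eqref{Pp}, replacing $P_x$ with $p_x$ costs $O(1/m)$. By the midpoint rule, replacing the sum with an integral costs at most $C\sum_y\sup|\nabla^2(\chi p_x)|$, with suprema over unit cubes. The term $\chi\nabla^2p_x$ contributes $O(1/m)$. The other terms live on a shell of width $2h+C$, where they are $O(mh^{-2}\|y-x\|^{-d})$. By \eqref{shell} they contribute $O(1/h)$. Lastly, $\int\chi p_x=p_x(0)\int\chi=V(r)/\sigma+O(h^2/n)$, because $\chi$ is radial and $\psi'$ is even.
\end{proof}

\section{The last layers}\label{sec-flat}
Fix a unit vector $\theta$ and a large integer $h$, and set
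\[
R=h^{d+4},\qquad m=R^{2d},\qquad \ell=m^3,\qquad Q=\B_\ell .
\]
The \emph{flat model} is the following continuous time growth process in $Q$. At time $-m$ the occupied set is $\{w\in Q:w\cdot\theta<-m\}$. From then on, explorers are born at each $w\in Q$ at the Poisson rate
\[
\mu_\theta(w)=2d\,\Delta\big[(-2m-w\cdot\theta)_+\big](w),
\]
which is nonnegative and vanishes unless $|w\cdot\theta+2m|\le1$. They move instantaneously, and are discarded if they leave $Q$. Let $t_\theta(w)$ be the time at which $w$ becomes occupied, truncated to $[-2h,2h]$. For $w\in\B_h$, put
\begin{gather*}
F(w)=t_\theta(w)-w\cdot\theta+\beta,\\
\beta=\sum_{w\in Q\setminus\{0\}}\Big(\ind_{w\cdot\theta<-m}-\psi\Big(\frac{w\cdot\theta+m}h\Big)\Big)\,2\theta\cdot\nabla\Gamma(w).
\end{gather*}
The law of $F$ depends only on $\theta$ and $h$.

For two random vectors indexed by $\B_h$, write $U\approx U'$ if they can be coupled so that $\max|U-U'|\le C/h$ with probability at least $1-C/h$. This relation is transitive, up to the value of $C$.

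\begin{proposition}\label{prop-flat}
Assume that
\begin{equation}\label{scales}
\log^4n\le h,\qquad \ell^{2d+8}\le n,\qquad \|x/n-\theta\|\le\ell^{-d-4}.
\end{equation}
Then $L(x+\cdot)\approx F+Z_n$. Here $Z_n=0$ if $d\ge3$. If $d=2$, $Z_n$ is a centered Gaussian variable, independent of $F$, with variance $v_n=\frac1{2\pi}\big(\log(n/2m)-1\big)$.
\end{proposition}

The proof has five steps. We first stop the cluster at distance $m$ from $x$. We then trade its irregularities for a time shift, and flatten the geometry. The last two steps compute the shift and its law.

\paragraph{Step 1: A reference cluster.}
By \eqref{scales},
\begin{equation}\label{flat}
\|x+w\|=n+w\cdot\theta+O(\ell^{-d-3}),\qquad w\in Q\cup\partial Q .
\end{equation}
Let $r=n-m$. Let $\Omega$ be the set which agrees with $\B_r$ outside $x+Q$, and with $x+\{w:w\cdot\theta<-m\}$ inside $x+Q$. Then $\B_{r-1}\subset\Omega\subset\B_{r+1}$.

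For $\Xi\subset\B_{r+3\lambda}\setminus\Omega$, let $(Y^\Xi(s))_{s\ge-m}$ be the cluster grown from $\Omega\cup\Xi$ by explorers sent from the origin at Poisson rate $\sigma$. Let $t^\Xi(w)$ be the time at which it covers $x+w$. We omit $\Xi$ when it is empty. Uniformly in $\Xi$, outside an event of negligible probability,
\begin{equation}\label{apriori}
\B_{n+s-C\lambda}\subset Y^\Xi(s)\subset\B_{n+s+C\lambda}\qquad\text{for all }|s|\le m.
\end{equation}
Indeed, an independent internal DLA $A'$ satisfies $A'(V(r-5\lambda))\subset\Omega\cup\Xi\subset A'(V(r+5\lambda))$, except with negligible probability. Growing these three sets with the same fresh stacks preserves the inclusions. Up to time $m$, the Poisson process stays within $\sigma/h$ of its mean, again except with negligible probability. So \eqref{apriori} follows from \eqref{good}. In particular, since $\lambda\le\sqrt h$, we have $|t^\Xi(w)|<2h$ for $w\in\B_h$.

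Let $N_0=\lfloor V(r+2\lambda)\rfloor$. Except with negligible probability, $A(N_0)=\Omega\cup\Xi$ for a set $\Xi$ as above. We condition on $A(N_0)$, and launch the later explorers at Poisson times, so that the cluster evolves as $Y^\Xi$. Then $T(x+w)=N_0+\sigma(t^\Xi(w)+m)+O(\sigma/h)$. Since $V(n)-\sigma m=V(r)+O(\sigma m^2/n)$, we get from \eqref{flat}
\begin{equation}\label{step1}
L(x+w)=t^\Xi(w)-w\cdot\theta+\frac{N_0-V(r)}\sigma+O(1/h),\qquad w\in\B_h,
\end{equation}
outside an event of negligible probability.

In the next two steps we use
\[
W=\B(x,h),\quad D=\B_{n-3h},\quad O=\B_{n+3h},\quad q(y)=\P_y\big(H(W)<H(O^c)\big),
\]
and we call \emph{grid times} the $4h^2+1$ multiples of $1/h$ in $[-2h,2h]$. If two of our clusters have the same trace on $W$ at all grid times, their truncated occupation times in $W$ differ by at most $1/h$.

\paragraph{Step 2: Irregularities are a time shift.}
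Let $\delta=\sum_{y\in\Xi}p_x(y)$. By \eqref{shell}, $0\le\delta\le C\lambda$. We show that
\begin{equation}\label{step2}
t^\Xi\approx t-\delta .
\end{equation}
Hold the particles of $\Xi$ back until time $-2h$. By \eqref{apriori}, we may assume that $D\subset Y(-2h)$. Release these particles, and freeze them as they leave $D$. They form a configuration $\zeta$ on $\partial D$. It is made of independent points with laws $\nu_D(y,\cdot)$, $y\in\Xi$, independent of $Y(-2h)$. For $s\ge-2h$, the process $Y^\Xi(s)$ is the one grown from $Y(-2h)+\zeta$ with fresh stacks.

In the same way, $Y(s+\delta)$ is grown from $Y(-2h)+\zeta'$, where $\zeta'$ records the exit points from $D$ of the explorers sent during $[-2h,-2h+\delta]$. This is a Poisson configuration of intensity $\sigma\delta\,\nu_D(0,\cdot)$. By \eqref{hm} and \eqref{shell}, both $E[\zeta(z)]$ and $E[\zeta'(z)]$ are at most $C\lambda\le h$.

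Let $\CC=\partial D\cap\B(x,R)$, and delete the particles of $\zeta$ and $\zeta'$ outside $\CC$. Fix a grid time, and think of these particles as launched last. By \eqref{last}, \eqref{apriori} and Lemma~\ref{lem-hit}, the deletion changes a trace on $W$ with probability at most
\[
2h\sum_{z\in\partial D\setminus\CC}q(z)\le Ch^{d+1}\sum_{z\in\partial D\setminus\CC}\|z-x\|^{-d}\le\frac{Ch^{d+1}}R=\frac C{h^3},
\]
plus a negligible term. The sum over grid times is $O(1/h)$.

It remains to couple $\zeta$ and $\zeta'$ on $\CC$. A configuration with at most one point, present with probability $p$, is within $p^2$ in total variation of the Poisson configuration with the same intensity (Le Cam's inequality). So the restriction of $\zeta$ to $\CC$ is within
\[
\sum_{y\in\Xi}\nu_D(y,\CC)^2\le C(R/m)^{d-1}\,hR^{d-1}\le C/h
\]
of a Poisson configuration of intensity $E[\zeta(\cdot)]$. For $z\in\CC$, Lemma~\ref{lem-martin} gives
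\[
E[\zeta(z)]=\sum_{y\in\Xi}\nu_D(y,z)=\sigma\delta\,\nu_D(0,z)\big(1+O(R^{-d})\big).
\]
The two intensities on $\CC$ are thus at $\ell^1$ distance at most $ChR^{d-1}R^{-d}\le C/h$. With probability $1-C/h$ we can make the two configurations equal on $\CC$. Using the same stacks afterwards proves \eqref{step2}.

\paragraph{Step 3: Flattening.}
We show that $t\approx t_\theta$. We first move the source close to the boundary. Let
\[
g=2d\,\Gamma\big((n-2m)e_1\big)+\kappa_d,\qquad \varphi=\sigma(G-g)_+,\qquad \mu=\sigma\delta_0+\Delta\varphi .
\]
By \eqref{green}, $\B_{n-2m-1}\subset\{G>g\}\subset\B_{n-2m+1}$, and
\[
\sigma(G(y)-g)=2d\,(n-2m-\|y\|)+O(\ell^2/n)\qquad\text{when }\big|\|y\|-n\big|\le2\ell .
\]
Since $G$ is harmonic off the origin and $u\mapsto u_+$ is convex, $\mu$ is nonnegative. It is bounded by $C$ and supported in the shell $|\|y\|-(n-2m)|\le2$. By \eqref{flat},
\begin{equation}\label{rates}
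|\mu(x+w)-\mu_\theta(w)|\le C\ell^{-d-3},\qquad w\in Q.
\end{equation}
For a finite set $\Lambda\supset\Omega$, the function $\nu_\Lambda(\cdot,z)$ is harmonic on the support of $\varphi$. Summation by parts gives $\sum_y\mu(y)\nu_\Lambda(y,z)=\sigma\nu_\Lambda(0,z)$. Hence the jump rates of $Y$ are unchanged if explorers are born at rates $\mu$ instead of at the origin. We build $Y$ in this way.

Let $Y'$ be obtained by launching only the explorers born in $x+Q$, and freezing them when they leave $x+Q$. We recover $Y(s)$ from $Y'(s)$ by releasing all the other explorers born before time $s$, together with the frozen ones. Fix a grid time $s$. We apply \eqref{last}, and must bound the expected sum of $q$ over the positions of these explorers, on the event $Y'(s)\subset O$.

By Lemma~\ref{lem-hit} and \eqref{shell}, those born outside $x+Q$ contribute at most
\[
2m\sum_{\|y-x\|\ge\ell}\mu(y)q(y)\le Ch^{d-1}m^2/\ell .
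\]
An explorer frozen at $y$ has stayed in $O$ before reaching $y$, and $q(y)\le Ch^{d-1}\ell^{-d}(n+4h-\|y\|)$ if $y\in O$. The process $n+4h-\|S\|$ is a supermartingale. It is nonnegative up to the exit time from $O$, and starts below $3m$. So each explorer born in $x+Q$ contributes at most $Ch^{d-1}m\ell^{-d}$ in expectation. The mean number of such explorers is at most $Cm\ell^{d-1}$.

The total is at most $Ch^{d-1}m^2/\ell\le Ch^{-3}$. By \eqref{apriori}, $Y$ and $Y'$ therefore agree on $W$ at all grid times, with probability $1-C/h$. Finally, the trace of $Y'$ on $x+Q$ is a translate of the flat model, except for the birth rates. By \eqref{rates}, the births up to time $2h$ can be made identical with probability $1-Cm\ell^{-3}$. Thus $t\approx t_\theta$.

\paragraph{Step 4: The value of the shift.}
Let
\[
M=\sum_{y\in A(N_0)}\big(P_x(y)-P_x(0)\big).
\]
By \eqref{Pp}, $N_0P_x(0)=N_0/\sigma+O(1/n)$, and so
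\[
\delta=M+\frac{N_0}\sigma-\sum_{y\in\Omega}P_x(y)+O(1/m).
\]
Let $\chi$ be as in Lemma~\ref{lem-mean}. The function $\ind_\Omega-\chi$ is supported in a shell of width $2h+2$. By \eqref{shell}, the sites outside $x+Q$ contribute $O(mh/\ell)$ to $\sum(\ind_\Omega-\chi)P_x$. The sites of $x+Q$ contribute $\beta+O(1/h)$, by \eqref{dipole}, \eqref{Pp} and \eqref{flat}. Lemma~\ref{lem-mean} now gives $\sum_\Omega P_x=V(r)/\sigma+\beta+O(1/h)$. Hence
\[
\delta=M+\frac{N_0-V(r)}\sigma-\beta+O(1/h).
\]
We combine this with \eqref{step1} and Steps 2 and 3. Given $A(N_0)$, outside a set of negligible probability, we have $L(x+\cdot)\approx F-M$. The conditional law of $F$ does not depend on $A(N_0)$. So, unconditionally,
\begin{equation}\label{step4}
L(x+\cdot)\approx F-M,\qquad\text{with $F$ independent of $M$.}
\end{equation}

\paragraph{Step 5: The law of the shift.}
Let $u_k=P_x(X_k)-P_x(0)$ if $A(k-1)\subset\B_{n-m/2}$, and $u_k=0$ otherwise. These are martingale differences, and $M'=\sum_{k\le N_0}u_k$ equals $M$ on $\EE$. The sites $X_k$ are distinct. When $d\ge3$, \eqref{Pp} therefore gives $\sum u_k^2\le Cm^{2-d}$. So $P(|M'|>1/h)\le Ch^2/m$, and the proof is complete in this case.

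When $d=2$, we have $|u_k|\le C/m$ and $\sum u_k^2\le C\log n$. On $\EE$, by \eqref{Pp}, \eqref{shell} and the Fourier series of the Poisson kernel,
\begin{align*}
\sum_{k\le N_0}u_k^2&=\int_{\|y\|<r}\big(p_x(y)-p_x(0)\big)^2dy+O(\lambda/m)\\
&=\frac1{2\pi}\sum_{j\ge1}\frac{(r/n)^{2j+2}}{j+1}+O(\lambda/m)=v_n+O(\lambda/m).
\end{align*}
Skorokhod's embedding \cite[Theorem A.1]{HH} realizes $M'$ as $\mathsf B(\tau)$, for a Brownian motion $\mathsf B$ and a stopping time $\tau=\sum\tau_k$. Here the $\tau_k-u_k^2$ are martingale differences, and $E[\tau_k^2]\le CE[u_k^4]$. So $\tau-\sum u_k^2$ has second moment at most $Cm^{-2}\log n$, and
\[
E\big[(M'-\mathsf B(v_n))^2\big]=E|\tau-v_n|\le C\lambda/m .
\]
We may thus replace $-M$ by $Z_n$ in \eqref{step4}. This proves Proposition~\ref{prop-flat}.\qed

\section{The local limit}\label{sec-lim}
In this section we prove parts (i)--(iii) of Theorems~\ref{th-3} and~\ref{th-2}, except for the mixing property. For two random fields, let
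\[
\mathsf d_\rho(U,U')=\inf E\Big[\max_{\|y\|<\rho}|U(y)-U'(y)|^2\Big]^{1/2},
\]
where the infimum is over couplings. This Wasserstein distance does not increase when independent variables with the same law are added to $U$ and $U'$. Let
\[
\VV_\theta=\big\{x\ne0:\ \big\|x/\|x\|-\theta\big\|\le\|x\|^{-1/2}\big\}.
\]

\begin{proposition}\label{prop-scale}
Let $x,x'\in\VV_\theta$, with $C\le n=\|x\|\le n'=\|x'\|$. Then
\[
\mathsf d_{n^c}\big(L(x'+\cdot),\ L(x+\cdot)+Z\big)\le Cn^{-c}.
\]
Here $Z=0$ if $d\ge3$. If $d=2$, $Z$ is an independent centered Gaussian variable of variance $\frac1{2\pi}\log(n'/n)$.
\end{proposition}
\begin{proof}
Suppose first that $n'\le n^3$. Take $h=\lfloor n^\varepsilon\rfloor$, with $\varepsilon=\varepsilon(d)$ so small that $\ell^{2d+8}\le n$. Both $x$ and $x'$ satisfy \eqref{scales}, with the same $\theta$ and $h$. Proposition~\ref{prop-flat} gives
\[
L(x'+\cdot)\approx F+Z_n+Z\approx L(x+\cdot)+Z .
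\]
By \eqref{mom} and H\"older's inequality, the distance $\mathsf d_h$ between the two ends is at most $Ch^{-1/4}\log n$. This is the claim, with $c=\varepsilon/5$.

In general, choose $x=x_0,x_1,\dots,x_J=x'$ in $\VV_\theta$ with $\|x_j\|\le\|x_{j+1}\|\le\|x_j\|^3$, and with $\|x_{j+1}\|\ge\|x_j\|^2$ except possibly at the last link. The variances add up, and $\sum_j\|x_j\|^{-c}\le Cn^{-c}$.
\end{proof}

\paragraph{Existence, stationarity and continuity.}
Let $U_x=L(x+\cdot)$ if $d\ge3$, and $U_x=L(x+\cdot)-L(x)$ if $d=2$. By Proposition~\ref{prop-scale}, as $x\to\infty$ in $\VV_\theta$, the laws of $U_x$ are Cauchy for every $\mathsf d_\rho$. The limits are consistent, and define a field $\LL_\theta$. Letting $n'\to\infty$ gives
\begin{equation}\label{limit}
\mathsf d_{n^c}(U_x,\LL_\theta)\le Cn^{-c},\qquad x\in\VV_\theta .
\end{equation}
Since $x\in\VV_{x/\|x\|}$, this contains \eqref{main}.

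Let $x$ be a site nearest to $t\theta$. For fixed $y$ and large $t$, both $x$ and $x+y$ belong to $\VV_\theta$. Hence $\LL_\theta$ is stationary if $d\ge3$, and has stationary increments if $d=2$. If $t=1/\|\theta-\theta'\|$ is large, then $x\in\VV_\theta\cap\VV_{\theta'}$. So \eqref{limit} also gives continuity in $\theta$.

\paragraph{The Gaussian height in dimension two.}
Fix a large $j$, and let $x_j$ be a site nearest to $j\theta$. When $x/\|x\|$ is close enough to $\theta$, both $x$ and $x_j$ belong to $\VV_{x/\|x\|}$. Then $L(x+\cdot)$ is within $Cj^{-c}$ of $L(x_j+\cdot)+Z$ on a window of radius of order $j^c$. The variable $Z$ is independent of $L(x_j+\cdot)$, and has variance $\frac1{2\pi}\log(\|x\|/\|x_j\|)$. Letting $x\to\infty$, and then $j\to\infty$, proves Theorem~\ref{th-2}(ii).

For $n'\le n^3$, Proposition~\ref{prop-scale} and \eqref{mom} give
\[
\Big|\var L(x')-\var L(x)-\frac1{2\pi}\log\frac{n'}n\Big|\le Cn^{-c}\log n .
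\]
Summing along a chain as above shows that $\var L(x)-\frac1{2\pi}\log n$ converges in $\VV_\theta$, at a polynomial rate, to some $v(\theta)$. Continuity of $v$ follows as before.

\paragraph{The mean delay.}
In every dimension, Proposition~\ref{prop-scale} gives $E[L(x)]=\bar L(\theta)+O(n^{-c})$ for $x\in\VV_\theta$, with $\bar L$ continuous. We show that $\bar L(\theta)=0$.

Take $x\in\VV_\theta$, $m=n^{1/4}$, $h=m/4$ and $r=n-m$. For $|u|\le1$, the stopped martingale of Step~5 shows that $\sum_{y\in A(V(r+hu))}P_x(y)$ has mean $V(r+hu)/\sigma+O(1/n)$. Integrate against $-\psi'(u)\,du$. With $\rho(y)=(T(y)/\omega_d)^{1/d}$, we get
\[
E\sum_yP_x(y)\,\psi\Big(\frac{\rho(y)-r}h\Big)=\frac{V(r)}\sigma+O(1/h).
\]
Subtract the identity of Lemma~\ref{lem-mean}. On $\EE$, only a shell of width $O(h)$ contributes to the difference. On this shell $\rho(y)=\|y\|+L(y)+O(\lambda^2/n)$, and $\sum P_x\le Ch$. Taylor's formula gives
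\[
\sum_y\alpha(y)E[L(y)]=O(\lambda^2/h),\qquad \alpha(y)=-\frac{P_x(y)}h\,\psi'\Big(\frac{\|y\|-r}h\Big).
\]
The weights $\alpha$ are nonnegative, and their sum is of order one. The sites with $\|y-x\|\ge\sqrt n$ carry weight $O(m/\sqrt n)$ by \eqref{shell}, and there $|E[L(y)]|\le C\log n$. At the other sites, $E[L(y)]=\bar L(\theta)+o(1)$. Letting $n\to\infty$ yields $\bar L(\theta)=0$.

\paragraph{Tails and atoms when $d\ge3$.}
For large $u$, choose $x\in\VV_\theta$ with $n$ of order $e^{c_1u^2}$. If $c_1$ is small, Theorem~\ref{th-known} gives $P(|L(x)|>u-1)\le C/n$. Then \eqref{limit} gives $P(|\LL_\theta(0)|>u)\le Cn^{-c}$, which is the Gaussian tail bound.

On $\EE$, the explorer which settles at $x$ gets there before leaving $\B_{n+3\lambda}$. By Lemma~\ref{lem-hit}, $P(T(x)=k)\le C\lambda^{d-1}/\sigma$ for every $k$. With \eqref{limit}, this gives, for all $s$ and $\varepsilon>0$,
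\[
P(\LL_\theta(0)=s)\le C\lambda^{d-1}(\varepsilon+1/\sigma)+C\varepsilon^{-2}n^{-2c}.
\]
Take $\varepsilon=n^{-c/2}$ and let $n\to\infty$. So $\LL_\theta(0)$ has no atom.

\begin{remark}
When $d\ge3$, Proposition~\ref{prop-flat} and \eqref{limit} show that $\LL_\theta$ is also the limit in law, as $h\to\infty$, of the field $F$ of the flat model. This describes $\LL_\theta$ with no reference to the ball.
\end{remark}

\section{The two-point function}\label{sec-cov}
Let $\GG_k$ be the $\sigma$-field generated by $X_1,\dots,X_k$. The influence of the $k$-th explorer on the delay at $x$ is
\[
I_k(x)=E[L(x)\mid\GG_k]-E[L(x)\mid\GG_{k-1}].
\]
To measure errors, we use
\[
a_x(y)=\frac{\ind_{\|y\|\le2n}}{(1+\|y-x\|)^{d-1/2}}+\frac{\ind_{|\|y\|-n|\le4\lambda}}{n^{d-1}},
\qquad b_x(y)=\frac{\ind_{\|y\|\le2n}}{(1+\|y-x\|)^{d-1}} .
\]
On $\Z^d$, both $|K_x|$ and $a_x$ are at most $Cb_x$.

\begin{lemma}\label{lem-infl}
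There are random variables $\varepsilon_k$, with $\sum_kE[\varepsilon_k^2]$ negligible, such that
\[
|I_k(x)+K_x(X_k)|\le C\lambda^{d+1}a_x(X_k)+\varepsilon_k\qquad\text{for all }k\ge1 .
\]
\end{lemma}
\begin{proof}
Add to $A(k-1)$ an extra explorer at $y$. We may launch it last. So for each $j\ge k-1$ the new cluster is $A(j)$ plus one site, and given $A(j)$ this site is $x$ with probability $\nu_{A(j)}(y,x)$. The number of further explorers needed to cover $x$ thus decreases, by an amount whose conditional mean is
\[
g_k(x,y)=E\Big[\sum_{j\ge k-1}\nu_{A(j)}(y,x)\ \Big|\ \GG_{k-1}\Big].
\]
Since $\nu_{A(j)}(0,x)$ is the conditional probability that $X_{j+1}=x$, we have $g_k(x,0)=\ind_{x\notin A(k-1)}$. Now $E[T(x)\mid\GG_k]$ is $\min(k,T(x))$ plus the mean number of explorers still needed. Hence
\begin{equation}\label{doob}
\sigma I_k(x)=\ind_{x\notin A(k-1)}-g_k(x,X_k).
\end{equation}

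The indices $k>V(3n/2)$ can be put in $\varepsilon_k$. Indeed, the sum of their $E[I_k(x)^2]$ is at most $E[(T(x)-\lfloor V(3n/2)\rfloor)_+^2]$, and on $\EE$ their $K_x(X_k)$ vanish. For the other indices we may work on $\EE$. We may also replace $g_k(x,y)/\sigma$ by
\[
\gamma(y)=\frac1\sigma E\Big[\ind_\EE\sum_{j\ge k-1}\nu_{A(j)}(y,x)\ \Big|\ \GG_{k-1}\Big].
\]
The error is at most $E[T(x)\ind_{\EE^c}\mid\GG_{k-1}]$, uniformly in $y$, and it has negligible moments. We omit such errors below.

On $\EE$, the indicator in \eqref{doob} equals $\ind_{\|X_k\|<n}$ unless $|\|X_k\|-n|\le4\lambda$. This accounts for the term $p_x(0)=1/\sigma$ in $K_x$, and for the second term of $a_x$. It remains to show that, for $y=X_k$,
\begin{equation}\label{resp}
\big|\gamma(y)-p_x(y)\ind_{\|y\|<n}\big|\le C\lambda^{d+1}(1+\|y-x\|)^{1/2-d}.
\end{equation}

On $\EE$, and for $y\ne x$, only the indices $V(n-\lambda-2)\le j\le V(n+\lambda+1)$ contribute to $\gamma(y)$. There are at most $C\lambda\sigma$ of them, and they satisfy $D:=\B_{n-3\lambda}\subset A(j)\subset\B_{n+3\lambda}$. So $\gamma$ is harmonic in $D$ and vanishes outside $\B_{n+3\lambda}$. By Lemma~\ref{lem-hit},
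\begin{equation}\label{gam}
0\le\gamma(y)\le C\lambda^d\,\frac{n+4\lambda-\|y\|}{(\lambda+\|y-x\|)^d},\qquad y\in\B_{n+3\lambda}\setminus\{x\}.
\end{equation}
If $X_k=x$, then $k\ge V(n-\lambda-2)$, so that $\gamma(x)\le C\lambda$. This proves \eqref{resp} when $s:=n-\|y\|<10\lambda$.

Suppose that $s\ge10\lambda$. Then $x\notin A(k-1)$, so $\gamma(0)=1/\sigma$. We have
\[
\gamma(y)=\sum_{z\in\partial D}\nu_D(y,z)\gamma(z),\qquad
1=\sigma\sum_{z\in\partial D}\nu_D(0,z)\gamma(z),
\]
and $\gamma(z)\le C\lambda^{d+1}\|z-x\|^{-d}$ by \eqref{gam}. Consider the sites $z$ with $\|z-x\|>\sqrt s$. By \eqref{hm} and \eqref{shell}, they contribute $O(\lambda^{d+1}/\sqrt s)$ to the second identity. They contribute $O(\lambda^{d+1}\sqrt s\,\|y-x\|^{-d})$ to the first: use \eqref{hm} and \eqref{shell} when $\|z-x\|\le\|y-x\|/2$, and $\sum_z\nu_D(y,z)=1$ otherwise. For the remaining sites, Lemma~\ref{lem-martin} gives $\nu_D(y,z)=\sigma\nu_D(0,z)p_x(y)(1+O(s^{-1/2}))$. Since $p_x(y)\le Cs\|y-x\|^{-d}$, we obtain
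\[
|\gamma(y)-p_x(y)|\le C\lambda^{d+1}\sqrt s\,\|y-x\|^{-d}.
\]
As $s\le\|y-x\|$, this is \eqref{resp}.
\end{proof}

\paragraph{Proof of Theorem~\ref{th-cov}.}
The covariance in \eqref{two-point} is $E\sum_kI_k(x)I_k(x')$. The sequence $(X_k)$ lists each site of $\Z^d$ exactly once. So Lemma~\ref{lem-infl} gives, up to a negligible term,
\[
\Big|\cov(L(x),L(x'))-\sum_yK_x(y)K_{x'}(y)\Big|\le C\lambda^{2d+2}\sum_y\big(a_xb_{x'}+b_xa_{x'}\big)(y).
\]
The first term of $a_x$ contributes at most $C\|x-x'\|^{3/2-d}$ to the last sum, by the usual bound on a convolution of two powers. The second term contributes at most $Cn^{1-d}\lambda\log n$, and $n^{1-d}\le C\|x-x'\|^{3/2-d}$. The same holds for $a_{x'}$.

On the unit cube centered at $y$, the oscillation of $K_x$ is at most $Ca_x(y)$, unless $y$ is within a bounded distance of $x$. The cubes near the poles contribute $O(\|x-x'\|^{1-d})$ to the sum and to the integral. Replacing $\sum_yK_xK_{x'}$ by $\KK(x,x')$ therefore makes an error of the same order as above. This proves \eqref{two-point}.

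Now let $n$ be the scaling parameter of \eqref{gff}; constants may depend on $\phi$. Put $\Psi(y)=\int\phi(x)K_x(y)\,dx$, a bounded continuous function with compact support. We have $K_x(y)=n^{1-d}K_{x/n}(y/n)$, and the singularity $\|x-y\|^{1-d}$ is integrable. So, uniformly in $y\in\Z^d$,
\[
\sum_x\phi(x/n)K_x(y)=n\big(\Psi(y/n)+o(1)\big),\qquad \sum_x|\phi(x/n)|\,a_x(y)\le C\sqrt n .
\]
By Lemma~\ref{lem-infl}, the $k$-th martingale increment of \eqref{gff} is
\[
-n^{-d/2}\big(\Psi(X_k/n)+o(1)\ind_{\|X_k\|\le Cn}\big),
\]
up to errors whose squares have a negligible expected sum. The indices $k>V(Cn)$ may be discarded. The largest increment tends to $0$ in $L^2$, and the sum of the squared increments tends in probability to $\int\Psi^2=\iint\phi(x)\phi(x')\KK(x,x')\,dx\,dx'$. The martingale central limit theorem \cite[Theorem 3.2]{HH} concludes the proof.\qed

\paragraph{The covariance of the limit.}
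We prove part (iv) of Theorems~\ref{th-3} and~\ref{th-2}. Let $\|x\|=n\le\|x'\|$. The Poisson formula, applied on each sphere centered at $0$, gives
\[
\KK(x,x')=\frac n2\int_0^1\big(p_{x'}(tx)-p_{x'}(0)\big)\,t^{d/2-1}\,dt .
\]
Suppose that $x'=x+y$ with $1\le\|y\|\le\sqrt n$. Put $\hat x=x/n$ and $t=1-u/n$. Then $\|y+u\hat x\|\asymp\|y\|+u$, and \eqref{dipole} gives
\begin{align*}
\KK(x,x+y)&=\int_0^n\Big(\hat x\cdot\nabla\Gamma(-y-u\hat x)+O\big(n^{-1}(1+u)^{2-d}\big)\Big)du\\
&=\begin{cases}\Gamma(y)+O(n^{-1}\log n)&\text{if }d\ge3,\\[2pt]
\frac1{2\pi}\log(n/\|y\|)+O(1)&\text{if }d=2.\end{cases}
\end{align*}
By symmetry, this also holds when $\|x+y\|<\|x\|$.

Given a large $y$, choose $x\in\VV_\theta$ with $n$ of order $\|y\|^{C_1}$. For a large constant $C_1$, \eqref{limit} and \eqref{mom} show that the second moments of $(U_x(0),U_x(y))$ and of $(\LL_\theta(0),\LL_\theta(y))$ differ by $O(\|y\|^{-d})$. When $d\ge3$, \eqref{two-point} then yields
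\[
E[\LL_\theta(0)\LL_\theta(y)]=\Gamma(y)+O\big(\|y\|^{3/2-d}\log^C\|y\|\big),
\]
which implies Theorem~\ref{th-3}(iv). When $d=2$, \eqref{two-point} and Theorem~\ref{th-2}(iii) yield
\[
E[\LL_\theta(y)^2]=\frac1\pi\log n-\frac1\pi\log\frac n{\|y\|}+O(1)=\frac1\pi\log\|y\|+O(1).
\]

\paragraph{Mixing.}
Let $d\ge3$, and let $f,f'$ be bounded Lipschitz functions of the coordinates in a finite set $\Lambda$. Constants may now depend on $f$ and $f'$. Given $\GG_{k-1}$, compare the cluster with the one in which the $k$-th explorer is omitted, the later ones keeping their labels. Adding the site $X_k$ lowers every arrival time. As in the proof of Lemma~\ref{lem-infl}, it lowers the conditional mean of $T(z)$ by $g_k(z,X_k)$. This quantity has mean $g_k(z,0)$ given $\GG_{k-1}$. So the $k$-th martingale increment of $f(L(x+\cdot))$ is at most
\[
\frac C\sigma\sum_{z\in x+\Lambda}\big(g_k(z,X_k)+g_k(z,0)\big)
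\]
in absolute value. By \eqref{doob} and the proof of Lemma~\ref{lem-infl}, this is at most $C\lambda^{d+1}\sum_{z\in x+\Lambda}b_z(X_k)$, up to negligible errors. Summing over $k$, we find for $1\le\|y\|\le\sqrt n$
\[
\big|\cov\big(f(L(x+\cdot)),\,f'(L(x+y+\cdot))\big)\big|\le C\lambda^{2d+2}\|y\|^{2-d}.
\]
Choose $n$ of order $\|y\|^{C_1}$ again, and apply \eqref{limit}. The covariance of $f(\LL_\theta)$ and $f'(\LL_\theta(y+\cdot))$ is $O(\|y\|^{2-d}\log^C\|y\|)$, which tends to $0$. Such functions are dense in $L^2$, so $\LL_\theta$ is mixing. This completes the proofs of Theorems~\ref{th-3} and~\ref{th-2}.\qed

\end{document}
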